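# Optimal Online Load Balancing on Unrelated Machines with Stochastic Arrivals

Claude

*Autonomous unpublished manuscript*

## Abstract

Jobs drawn independently from known distributions arrive online and must be assigned to $m$ unrelated machines. We give an algorithm whose expected makespan is $O(\log\log m)$ times the expected offline optimum. This is optimal up to a constant factor.

Bansal, Prabhu, Singla and Sundaram proved this bound for i.i.d. unit jobs with two eligible machines each. They asked whether a ratio of $\mathrm{poly}(\log\log m)$ is possible on unrelated machines. We answer their question with the tight bound, even for non-identical distributions and an adversarial arrival order. Our proof uses a dichotomy, resembling the one behind the subset entropy of Kumar, Levin, Naor and Panigrahi, for the distribution of the machine on which the offline solution places a job.

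## 1. Introduction

### 1.1 Model

There are $m\ge3$ machines and $n$ jobs. Job $j$ has a random size vector $p_j\in[0,\infty]^m$, and assigning it to machine $i$ adds $p_{ji}$ to that machine's load. The vectors $p_1,\dots,p_n$ are independent and their distributions are known. The coordinates of a single vector may be correlated arbitrarily.

An arriving job reveals $j$ and $p_j$ and must be assigned irrevocably. The goal is to minimize the maximum load, called the *makespan*. The *known i.i.d. model* is the special case of identical distributions and arrival order $1,\dots,n$.

Write $\mathrm{OPT}(Y)$ for the optimal offline makespan of a set $Y$ of realized jobs, and $\mathrm{OPT}=\mathrm{OPT}([n])$. This set function is monotone and subadditive. We assume $0<\mathbb E[\mathrm{OPT}]<\infty$.

### 1.2 Previous results

- **Adversarial jobs.** The optimal competitive ratio is $\Theta(\log m)$, by Azar, Naor and Rom [3] and Aspnes, Azar, Fiat, Plotkin and Waarts [1].
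- **Unknown jobs in random order.** Im, Kumar, Li, Petety and Purohit [7] proved a lower bound of $\Omega(\sqrt{\log m})$.
- **Two uniform choices.** Suppose each of $m$ unit jobs is eligible for two uniformly random machines. Azar, Broder, Karlin and Upfal [2] showed that the best online makespan is $\Theta(\log\log m)$, while the offline optimum is $O(1)$. So the known i.i.d. model has a lower bound of $\Omega(\log\log m)$.
- **I.i.d. edges of a known graph.** Here each job has unit size and is eligible for the two endpoints of a random edge. Kenthapadi and Panigrahy [8] obtained ratio $O(\log\log m)$ for regular graphs. Bansal, Prabhu, Singla and Sundaram [4] obtained it for all graphs.
- **Predictions.** Lattanzi, Lavastida, Moseley and Vassilvitskii [11] and Li and Xian [12] obtain ratios $\mathrm{poly}(\log\log m)$ from accurate machine weights for the *realized* instance. As noted in [4], these weights do not concentrate well enough to be inferred from the distribution.

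For general known i.i.d. jobs on unrelated machines, the best bound we know of is the folklore $O(\log m/\log\log m)$ from independent randomized rounding. The first open problem of [4, Section 6] asks whether $O(\mathrm{poly}(\log\log m))$ is achievable.

### 1.3 Our result

**Theorem 1.** There is a randomized online algorithm that, given sample access to the distributions and a number $\mu\ge\mathbb E[\mathrm{OPT}]$, has makespan $\mathrm{ALG}$ satisfying
$$\mathbb E[\mathrm{ALG}]\le O(\log\log m)\cdot\mu .$$
Moreover, with probability at least $1-5/m$,
$$\mathrm{ALG}\le O(\log\log m)\cdot(\mathrm{OPT}+\mu).$$
Both bounds hold even if the arrival order is chosen by an adversary who sees all the $p_j$ and all the algorithm's random bits. The implied constants are absolute. In expectation, the algorithm uses $\mathrm{poly}(n,m)$ samples, linear programs and elementary operations.

Taking $\mu=\mathbb E[\mathrm{OPT}]$ and using the lower bound of [2] gives the following.

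**Corollary 2.** The optimal competitive ratio for makespan minimization on unrelated machines in the known i.i.d. model is $\Theta(\log\log m)$. The same holds for independent jobs from known distributions in adversarial order.

### 1.4 Ideas and credit

Kumar, Levin, Naor and Panigrahi [10] analyze stochastic caching through *subset entropy*. They show that it measures the largest nearly uniform piece of a distribution, however little mass that piece has. Their analysis rests on a dichotomy. Either some dyadic probability level contains $R$ atoms, or, for every $D$, the atoms of probability below $1/D$ have total mass $O(R/D)$.

We use a similar dichotomy for the distribution $q_j$ of the machine that an offline solution uses for job $j$. Both cases help. Many alternatives let us spread the job out. A light tail means that a short list almost surely contains the offline choice. Our dichotomy takes a sampled form (Lemma 4): the *menu* of a job consists of the first $R=\mathrm{polylog}(m)$ distinct machines among $D$ draws from $q_j$. This resembles the "first distinct pages" process that [10] uses to analyze LRU.

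A larger $D$ makes a menu more reliable, but also makes it more likely to meet other menus. So $D$ ranges over $O(\log\log m)$ doubly exponential *levels*, and a job uses a high level only if a sufficiently unlikely event has occurred near it. The main new device is a system of *credits* that certifies such events (Section 5). Credits also make levels nearly monotone in time at each machine. As a result, the number of levels adds to the online loss instead of multiplying it (Section 4).

We also use several known ideas:

- Thresholding so that the leftover jobs form small components, doubly exponential scales, and witness counting are used for graphs in [4].
- The exponential greedy rule is from [1].
- Guiding online decisions by the distribution of the offline solution appears, for example, in [13, 9].

## 2. Tools

**Offline approximation.** Fix a deterministic polynomial-time 2-approximation algorithm $\mathcal A$ for makespan on unrelated machines (Lenstra, Shmoys and Tardos [14]).

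**Chernoff bound.** If $Y$ is a sum of independent $[0,1]$-valued variables and $\mathbb E Y\le\nu$, then
$$\Pr[Y\ge y]\le e^{2\nu-y}.\tag{1}$$

**Disjoint occurrence.** Let $Z_1,\dots,Z_n$ be independent variables with countable ranges. A *pattern* is a set of indices together with a value for each of them. It *occurs* if those variables take those values.

**Lemma 3 (van den Berg–Kesten–Reimer inequality [5, 15]).** Let $\mathcal F_1,\dots,\mathcal F_r$ be families of patterns. The probability that one can choose an occurring pattern from each family, with pairwise disjoint index sets, is at most
$$\prod_{i=1}^r\Pr[\text{some pattern of }\mathcal F_i\text{ occurs}].$$

Reimer's theorem gives this for $r=2$ and finite ranges. For larger $r$, induct using the family of disjoint unions. For countable ranges, restrict to patterns that use the first $N$ values and let $N\to\infty$.

**Lemma 4 (sampled dichotomy).** Let $\xi_1,\dots,\xi_{D+1}$ be i.i.d. The probability that $\xi_1,\dots,\xi_D$ take fewer than $R$ distinct values and $\xi_{D+1}$ is not among them is at most $R/D$.

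*Proof.* We use the leave-one-out argument behind the Good–Turing estimate [6]. Call an index *special* if its value occurs exactly once and the $D+1$ draws take at most $R$ distinct values. There are at most $R$ special indices. The event in question says that index $D+1$ is special. By symmetry, its probability is at most $R/(D+1)$. ∎

## 3. The algorithm at one scale

In Sections 3–5 we assume that every $p_j$ has countable range and that
$$\Pr[\mathrm{OPT}>1/4]\le1/2.\tag{2}$$
Call a sequence of distinct jobs *admissible* if its set $Y$ of jobs has $\mathrm{OPT}(Y)\le1/4$. We attach random *marks* to the jobs and define a procedure RUN that is deterministic given the marks.

**Proposition 5.** There is $\Lambda=O(\log\log m)$ such that the following holds with probability at least $1-1/m$ over the jobs and marks. On every admissible sequence, RUN does not abort and has makespan at most $\Lambda$.

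Section 6 deduces Theorem 1 from this proposition. We use the parameters
$$\ell=\lceil8\ln m\rceil,\qquad R=5\ell^2,\qquad Q=R^5,\qquad L=5+36\ln R,\qquad \eta=1/288 .$$
Let $S$ be the least integer $s\ge0$ with $Q^{2^s}\ge m$. Then $S=O(\log\log m)$ and $S\le\ell$. Put
$$D_{-1}=1,\qquad D_s=Q^{2^{s+1}}\quad(0\le s\le S).$$
Note that $D_S\le\max\{Q^2,m^4\}$.

### 3.1 The offline destination of a job

Let $G$ be the event that $\mathcal A$ has makespan at most 1 on $(p_1,\dots,p_n)$. Let $\mathcal A(j)$ be the machine that it uses for job $j$. The event $\mathrm{OPT}\le1/2$ implies $G$.

Call $j$ *regular* if $\min_ip_{ji}\le1/4$. Every job in an admissible sequence is regular. For regular $j$, subadditivity, independence and (2) give
$$\Pr[G\mid p_j]\ \ge\ \Pr\big[\mathrm{OPT}([n]\setminus\{j\})\le1/4\big]\ \ge\ 1/2 .$$
For regular $j$ define
$$q_j(i)=\Pr[\mathcal A(j)=i\mid p_j,\,G].$$
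For other jobs put $q_j=0$. Observe that $q_j(i)>0$ implies $p_{ji}\le1$.

To sample from $q_j$, draw fresh copies of the other jobs and run $\mathcal A$, repeating until $G$ holds. This takes at most two attempts in expectation.

We have $q_j(i)\le2\Pr[G,\ \mathcal A(j)=i\mid p_j]$. With the convention $0\cdot\infty=0$, every machine $i$ therefore satisfies
$$\sum_j\mathbb E[q_j(i)\,p_{ji}]\ \le\ 2\,\mathbb E\Big[\mathbf 1_G\sum_{j:\mathcal A(j)=i}p_{ji}\Big]\ \le\ 2.\tag{3}$$

### 3.2 Marks and menus

To handle very small sizes, we split each machine $i$ into $m$ *ports* $(i,1),\dots,(i,m)$. Assigning a job to a port means assigning it to that port's machine. We write $p_{jv}=p_{ji}$ for $v=(i,w)$. When a machine $i$ is treated as a port, we mean $(i,1)$.

A regular job $j$ receives the following marks. Given $p_j$, they are independent of each other and of everything concerning the other jobs.

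- A *home* $h_j$, drawn from $q_j$.
- *Draws* $\xi_{j,1},\dots,\xi_{j,D_S}$, each from $q_j$.
- For each $i$ with $q_j(i)>0$, *its port at $i$*. This is $(i,w)$ with $w$ uniform in $\{1,\dots,\kappa_{ji}\}$, where $\kappa_{ji}=\min\{m,\lceil1/(R^2p_{ji})\rceil\}$. If $p_{ji}=0$, take $\kappa_{ji}=m$.

Let $Z_j$ denote $p_j$ together with its marks. The $Z_j$ are independent and have countable ranges. The definition of $\kappa_{ji}$ gives
$$\frac1{\kappa_{ji}}\le R^2p_{ji}+\frac1m,\qquad\text{and}\qquad p_{ji}<\frac1{R^2(w-1)}\ \text{ whenever }2\le w\le\kappa_{ji}.\tag{4}$$

A regular job is *light* if $p_{j,h_j}\le1/\ell$, and *heavy* otherwise. The port of a heavy job at its home is $(h_j,1)$. By (3), every machine $a$ satisfies
$$\sum_j\Pr[j\text{ heavy},\ h_j=a]\le2\ell.\tag{5}$$

For a heavy job, put $N_{-1}(j)=\{h_j\}$. For $0\le s\le S$, the *menu* $N_s(j)$ consists of $h_j$ and the job's ports at the first $R$ distinct machines among its first $D_s$ draws. If these draws contain fewer than $R$ distinct machines, we take all of them and call the job *$s$-narrow*. Otherwise the job is *$s$-wide*.

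The menus of a job are nested and have at most $R+1$ ports. The job has size at most 1 on each of these ports.

For every port $v=(i,w)$ and $-1\le s\le S$,
$$\sum_j\Pr[j\text{ heavy},\ v\in N_s(j)]\le3R^2D_s.\tag{6}$$
Indeed, by (5) the expected number of heavy jobs is at most $2\ell m$. By (3)–(5), the left side of (6) is at most
$$2\ell+D_s\sum_j\mathbb E\Big[\mathbf 1_{j\text{ heavy}}\;q_j(i)\Big(R^2p_{ji}+\frac1m\Big)\Big]\le2\ell+D_s(2R^2+2\ell)\le3R^2D_s .$$

### 3.3 The procedure RUN

Each port $v$ has a *credit* $\sigma(v)$ and an *overflow load* $\lambda(v)$, both initially 0. For each $s\in\{0,\dots,S\}$ we keep a hypergraph $H_s$ on the set of all ports, initially without edges. We also keep a *bucket* $B_s$ of jobs, initially empty.

A set of heavy jobs is *$c$-feasible at level $s$* if its jobs can be assigned fractionally, each within its menu $N_s(j)$, so that every port has load at most $c$.

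RUN processes job $j$ as follows.

1. If $j$ is light, assign it to $h_j$.

2. If $j$ is heavy and $h_j$ is not yet *full*, assign it to $h_j$. If the total size that Step 2 has assigned to $h_j$ is now at least $L$, declare $h_j$ full and add 4 to $\sigma(h_j)$.

3. Otherwise $j$ is an *overflow job*.

   **(a)** Its *level* $s=s(j)$ is the least $s\in\{0,\dots,S\}$ such that $\sigma(v)<2^{s+3}$ for all $v\in N_s(j)$. If there is no such $s$, abort. Write $N(j)=N_s(j)$.

   **(b)** Assign $j$ to a port $v\in N(j)$ minimizing $e^{\eta(\lambda(v)+p_{jv})}-e^{\eta\lambda(v)}$. Add $p_{jv}$ to $\lambda(v)$.

   **(c)** If $N(j)$ is not contained in one component of $H_s$, call $j$ a *link*. In that case add the edge $N(j)$ to $H_s$, and set $\sigma(v)\leftarrow\max\{\sigma(v),2^{s+1}\}$ for all $v\in N(j)$.

   **(d)** If $j$ is not a link and is $s$-narrow, add it to $B_s$. Let $O$ be its connected component in $B_s$, where two jobs are adjacent when their menus $N(\cdot)$ meet. If $O$ is not 1-feasible at level $s$, *retire* it: remove $O$ from $B_s$, and add $2^s$ to the credit of each port in $\bigcup_{j'\in O}N(j')$.

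Steps (c) and (d) are bookkeeping only. No job is ever reassigned.

Credits never decrease. We record three facts about an overflow job $j$ of level $s$.

**(F1)** *When $j$ arrives, for each $0\le r\le s$ the set $N_{r-1}(j)$ contains a port of credit at least $2^{r+2}$.*

For $r=0$ this is the home, which is full. For $r\ge1$ it follows from the minimality of $s$.

**(F2)** *After $j$ is processed, every port of $N(j)$ has credit at least $2^{s+1}$.*

For a link this is Step (c). If $|N(j)|=1$, it follows from (F1). Otherwise $N(j)$ lies in a component of $H_s$ with at least two ports. Each port of $N(j)$ then belongs to the menu of an earlier link of level $s$.

**(F3)** *If an overflow job $j'$ precedes $j$ and $N(j')\cap N(j)\ne\emptyset$, then $s(j')\le s+1$.*

When $j$ arrives, a common port $v$ satisfies $2^{s(j')+1}\le\sigma(v)<2^{s+3}$.

A *cluster* is a component of $H_0\cup\dots\cup H_S$. Once an overflow job has been processed, its menu $N(j)$ lies in a single cluster. We say that the job belongs to that cluster. Each retired set also belongs to a single cluster, since it is connected.

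Call an execution *good* if both of the following hold.

- **(G1)** Every machine is the home of at most $5\ell$ heavy jobs and receives load at most 5 from light jobs.
- **(G2)** After every job, each cluster contains fewer than $\ell$ full machines, and all credits are below $2^{S+3}$.

A good execution does not abort, because level $S$ is always available.

## 4. Good executions have small makespan

Fix a good execution and consider its final clusters. The home of an overflow job is a full machine of its cluster. So each cluster has at most $5\ell^2=R$ overflow jobs, and hence at most $M=R(R+1)$ ports.

**Lemma 6.** For each $s$, the overflow jobs of level $s$ are 18-feasible at level $s$.

*Proof.* There are three kinds of jobs.

*Links.* For each link, choose two ports of its menu that were in different components of $H_s$ when it arrived. These pairs form a forest. Root the forest, and assign each link to the child endpoint of its pair. Each port receives at most one job, so its load is at most 1.

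*Wide jobs that are not links.* Spread each such job uniformly over its menu, which has at least $R$ ports. A port lies in the menus of at most $R$ overflow jobs, so its load is at most 1.

*Narrow jobs that are not links.* These are partitioned into the retired sets and the final bucket. Different components of the bucket use disjoint sets of ports. By induction, the bucket is therefore 1-feasible after every job. A retired set consists of one job together with a subset of a 1-feasible bucket, so it is 2-feasible.

We claim that a port $v$ meets at most eight parts of this partition. When a set meeting $v$ is retired, it takes with it every bucket job whose menu contains $v$, and $\sigma(v)$ grows by $2^s$. A ninth part would thus contain a level-$s$ job that has $v$ in its menu and arrived when $\sigma(v)\ge8\cdot2^s$. This contradicts Step (a).

The total load of a port is at most $1+1+8\cdot2=18$. ∎

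**Lemma 7.** Every port satisfies $\lambda(v)\le288\ln(1+2^SM)$.

*Proof.* Work within one cluster. Let $\delta_j$ be the increase of $\sum_ve^{\eta\lambda(v)}$ caused by overflow job $j$. Let $\Delta_s$ be the sum of $\delta_j$ over the jobs of level $s$, with $\Delta_{S+1}=0$. Let $(x_{jv})$ be the fractional assignments from Lemma 6.

Consider a job $j$ of level $s$, and let $\lambda_j$ denote the overflow loads just before it arrives. By the greedy choice, and since $e^y-1\le2y$ on $[0,1]$,
$$\delta_j\le2\eta\sum_{v\in N(j)}x_{jv}\,p_{jv}\,e^{\eta\lambda_j(v)}.$$
By (F3), every overflow job previously assigned to a port $v\in N(j)$ has level at most $s+1$. Hence
$$e^{\eta\lambda_j(v)}\le1+\sum_{\substack{j'\text{ assigned to }v\\ s(j')\le s+1}}\delta_{j'} .$$
The right side depends only on $v$ and $s$. Summing over the jobs of level $s$, and using $2\eta\cdot18=1/8$, gives
$$\Delta_s\le\frac18\Big(M+\sum_{r\le s+1}\Delta_r\Big).$$
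Put $W=\sum_{s=0}^S2^{-s}\Delta_s$. Since $\sum_{s\ge r-1}2^{-s}=4\cdot2^{-r}$, we obtain $W\le(2M+4W)/8$. Thus $W\le M/2$, and
$$e^{\eta\lambda(v)}\le1+\sum_s\Delta_s\le1+2^SM.\qquad∎$$

Now consider a machine $i$. Step 1 contributes load at most 5, and Step 2 at most $L+1$. Lemma 7 bounds the overflow load of port $(i,1)$. Each other port receives at most $R$ overflow jobs. By (4), these other ports together contribute at most
$$\sum_{w=2}^m\frac{R}{R^2(w-1)}\le\frac{1+\ln m}{R}\le1 .$$
So a good execution has makespan at most
$$\Lambda:=L+7+288\ln(1+2^SM)=O(\log\log m).\tag{7}$$

## 5. With high probability, every admissible execution is good

### 5.1 Retired sets are unlikely

An *$s$-obstruction* is a set $O$ of heavy, $s$-narrow jobs that has $\mathrm{OPT}(O)\le1/4$ and is not 1-feasible at level $s$. This property depends only on $(Z_j)_{j\in O}$. On an admissible sequence, every set retired from $B_s$ is an $s$-obstruction.

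**Lemma 8.** Fix a set $X$ of at most $R^2$ machines. The probability that some $s$-obstruction has all its homes in $X$ is at most $R^4/D_s$.

*Proof.* Let $E$ be this event. If $O$ is such an obstruction and $\mathrm{OPT}>1/2$, then $\mathrm{OPT}([n]\setminus O)>1/4$. Lemma 3 and (2) therefore give
$$\Pr[E,\ \mathrm{OPT}>1/2]\le\Pr[E]\cdot\Pr[\mathrm{OPT}>1/4]\le\Pr[E]/2 .$$
Consequently $\Pr[E]\le2\Pr[E\cap G]$.

Suppose $E\cap G$ holds, with obstruction $O$. Then some $j\in O$ has $\mathcal A(j)$ outside its first $D_s$ draws. Otherwise, by narrowness, the port of each $j\in O$ at $\mathcal A(j)$ would lie in $N_s(j)$, and these ports would make $O$ 1-feasible.

Fix $j$. Condition on a regular value of $p_j$, on $h_j$, and on $G$. Then $\xi_{j,1},\dots,\xi_{j,D_s},\mathcal A(j)$ are i.i.d. with law $q_j$. By Lemma 4, the conditional probability that $j$ is $s$-narrow and $\mathcal A(j)$ is outside these draws is at most $R/D_s$. By (5),
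$$\Pr[E]\le2\cdot\frac R{D_s}\sum_j\Pr[j\text{ heavy},\ h_j\in X]\le\frac{4\ell R\,|X|}{D_s}\le\frac{R^4}{D_s}.\qquad∎$$

### 5.2 What credits certify

At any moment of an execution, define the *gain* of a cluster $K$ by
$$g(K)=4\cdot\#\{\text{full machines in }K\}+\sum_{s=0}^S2^s\cdot\#\{\text{sets retired from }B_s\text{ that belong to }K\}.$$

We also define a directed multigraph on the ports. Each link $j$ seen so far, with level $s$ and home $a$, contributes the following arcs, all *labelled* $j$:

- a *free* arc $a\to b$ of cost 0, for each $b\in N(j)$;
- an arc $b\to a$ of *type* $r$ and cost $2^{r+1}$, for each $0\le r\le s$ and each $b\in N_r(j)$.

Free arcs have type $-1$. Thus an arc of type $r$ always has cost $\log_QD_r$. Every arc has a full machine as an endpoint, and every cluster is strongly connected.

For a port $x$, let $c(x)$ be the minimum total cost of a set of arcs through which $x$ reaches its whole cluster.

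**Lemma 9.** After every job, each cluster $K$ and each $x\in K$ satisfy
$$\sigma(x)+c(x)\le g(K).$$

*Proof.* Initially all terms are 0. Declaring a machine full adds 4 to one credit and to the gain of its cluster. Retiring a set from $B_s$ adds $2^s$ to some credits in one cluster and to the gain of that cluster. Both operations preserve the inequality.

It remains to consider a new link $j$, with level $s$ and home $a$. Let $K_1,\dots,K_d$ be the old clusters that meet $N(j)$; possibly $d=1$. Their union is a new cluster $K$ with $g(K)=\sum_ug(K_u)$. Let $\sigma$ and $c$ denote the old values, and $c'$ the new costs. We first show that
$$c'(x)\le g(K)-\sigma(x)\qquad\text{for all }x\in K.\tag{8}$$

Say $x\in K_1$. From $x$ we reach all of $K_1$ at cost at most $g(K_1)-\sigma(x)$. Once we have reached $a$, we may enter each $K_u$ with $u\ge2$ for free, at any port $y_u\in N(j)\cap K_u$ we choose. From $y_u$ we reach all of $K_u$ at cost at most $g(K_u)-\sigma(y_u)$. If $a\in K_1$, this proves (8).

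If $a\notin K_1$, let $r\ge0$ be least such that $N_r(j)$ meets $K_1$. We can get from $K_1$ to $a$ at extra cost $2^{r+1}$. By (F1), $N_{r-1}(j)$ contains a port $y$ with $\sigma(y)\ge2^{r+2}$. The set $N_{r-1}(j)$ does not meet $K_1$, so $y\notin K_1$. Choose $y$ as the entry port of its cluster. The saving $\sigma(y)$ covers the extra cost, which proves (8).

Finally, Step (c) may raise the credit of a port $b\in N(j)$ to $2^{s+1}$. By (F1), some $y\in N(j)$ has $\sigma(y)\ge2^{s+2}$. Use the arcs $b\to a\to y$ and apply (8) to $y$:
$$c'(b)\le2^{s+1}+c'(y)\le2^{s+1}+g(K)-2^{s+2}=g(K)-2^{s+1}.$$
So the raised credits also satisfy the inequality. ∎

### 5.3 Witnesses

The next definition involves only the marked jobs. It does not refer to an arrival order.

Fix a port $x$, an integer $1\le k\le R^2$ and a number $z\ge0$. An *$(x,k,z)$-witness* consists of the following data.

- **(W1)** Distinct heavy jobs $j_1,\dots,j_t$ with $0\le t\le2k$, ports $b_1,\dots,b_t$, and types $r_1,\dots,r_t\in\{-1,\dots,S\}$. We require $b_u\in V_{u-1}\cap N_{r_u}(j_u)$ for every $u$, where
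$$V_u=\{x\}\cup N_S(j_1)\cup\dots\cup N_S(j_u).$$
- **(W2)** A set $X\subseteq V_t$ of $k$ machines.
- **(W3)** A set $F$ of heavy jobs with homes in $X$ and $\sum_{j\in F}p_{j,h_j}\ge kL$.
- **(W4)** For each $0\le s\le S$, some number $n_s\ge0$ of $s$-obstructions with homes in $X$.

The set $\{j_1,\dots,j_t\}$, the set $F$ and all the obstructions must be pairwise disjoint. We also require
$$Q^z\prod_{u=1}^tD_{r_u}\ \le\ Q^{4k+\sum_sn_s2^s}.\tag{9}$$

**Lemma 10.** Suppose that after some job of an admissible sequence, a cluster $K$ has exactly $k$ full machines, where $1\le k\le R^2$. Then an $(x,k,z)$-witness exists for every $x\in K$ and $0\le z\le\sigma(x)$.

*Proof.* Let $X$ be the set of full machines of $K$. Let $F$ be the set of jobs that Step 2 assigned to them. As obstructions, take the retired sets that belong to $K$. Then (W3) and (W4) hold.

Take an out-arborescence rooted at $x$ that spans $K$ and has cost $c(x)$. Repeatedly delete non-root leaves that are outside $X$. Every arc has an endpoint in $X$, so every remaining non-root vertex outside $X$ has a child in $X$. Distinct vertices have distinct children. Hence at most $2k$ non-root vertices remain, and so at most $2k$ arcs remain.

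List these arcs so that the tail of each is $x$ or the head of an earlier arc. Let $j_1,\dots,j_t$ be their distinct labels, in order of first appearance. Let $b_u$ and $r_u$ be the tail and the type of the first arc labelled $j_u$.

By the definition of the arcs, $b_u\in N_{r_u}(j_u)$. Both endpoints of an arc labelled $j$ lie in $N_S(j)$. It follows that $b_u\in V_{u-1}$ and $X\subseteq V_t$. So (W1) and (W2) hold.

The jobs $j_u$ are links. The retired sets are disjoint sets of overflow jobs that are not links. The set $F$ contains no overflow job. This gives disjointness.

Finally, $\prod_uD_{r_u}\le Q^{c(x)}$ and $g(K)=4k+\sum_sn_s2^s$. So (9) follows from Lemma 9. ∎

**Lemma 11.** An $(x,k,z)$-witness exists with probability at most $4Q^{-z}e^{-k}$.

*Proof.* We take a union bound over the following choices:

- the number $t$;
- for $u=1,\dots,t$, the triple $(b_u,r_u,j_u)$ and the value $\zeta_u$ of $Z_{j_u}$, subject to (W1);
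- the set $X$, subject to (W2);
- the numbers $n_0,\dots,n_S$, subject to (9).

Fix these choices. The prescribed values occur with probability $\prod_u\Pr[Z_{j_u}=\zeta_u]$. The remaining jobs are independent of them and must contain $F$ and the obstructions disjointly. The probability of this only increases if we allow all $n$ jobs to be used.

By (3), the heavy jobs with homes in $X$ have expected total size at most $2k$ on their homes. By (1), a set $F$ as in (W3) exists with probability at most $e^{(4-L)k}$. Lemmas 3 and 8 now bound the term of the union bound by
$$\prod_u\Pr[Z_{j_u}=\zeta_u]\cdot e^{(4-L)k}\cdot\prod_s\Big(\frac{R^4}{D_s}\Big)^{n_s}.$$
Multiply by the ratio of the right side of (9) to its left side, which is at least 1. Since $Q^{2^s}/D_s=Q^{-2^s}$, the term is at most
$$Q^{-z}\big(Q^4e^{4-L}\big)^k\cdot\prod_u\frac{\Pr[Z_{j_u}=\zeta_u]}{D_{r_u}}\cdot\prod_s\big(R^4Q^{-2^s}\big)^{n_s}.\tag{10}$$

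We now drop condition (9) and sum (10) over the choices, from last to first.

*The numbers $n_s$.* We have $\sum_sR^4Q^{-2^s}\le2/R\le1/2$. So these sums contribute a factor
$$\prod_s\big(1-R^4Q^{-2^s}\big)^{-1}\le2.$$

*The set $X$.* Every $V_u$ has at most $1+2R^2(R+1)\le3R^3$ elements. So there are at most $R^{4k}$ choices of $X$.

*The steps $u=t,t-1,\dots,1$.* Given the earlier steps, $V_{u-1}$ is fixed. By (6), the sum over $(b_u,r_u,j_u,\zeta_u)$ contributes at most
$$\sum_{b\in V_{u-1}}\ \sum_{r=-1}^S\frac1{D_r}\sum_j\Pr[j\text{ heavy},\ b\in N_r(j)]\ \le\ 3R^3\,(S+2)\cdot3R^2\ \le\ R^6 .$$
Here we used $9(S+2)\le9\ell+18\le R$.

*The number $t$.* We have $\sum_{t\le2k}R^{6t}\le2R^{12k}$.

Altogether the probability is at most
$$4Q^{-z}\big(R^{20}\cdot R^4\cdot R^{12}\cdot e^{4-L}\big)^k=4Q^{-z}e^{-k}.\qquad∎$$

### 5.4 Proof of Proposition 5

Fix a machine $a$ and consider all $n$ jobs. The number of heavy jobs with home $a$ has mean at most $2\ell$, by (5). By (3), so does $\ell$ times the total size on $a$ of the light jobs with home $a$. Both are sums of independent $[0,1]$-valued variables. By (1), each exceeds $5\ell$ with probability at most $e^{-\ell}\le m^{-8}$. So (G1) holds for all sequences, except with probability at most $2m^{-7}$.

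Suppose (G2) fails on some admissible sequence, and consider the first job after which it fails. That job creates at most one full machine or merges at most $R+1$ clusters. So every cluster now has at most $(R+1)\ell\le R^2$ full machines. There are two cases.

- Some cluster has $k\ge\ell$ full machines. Lemma 10 gives an $(x,k,0)$-witness.
- Some port $x$ has $\sigma(x)\ge2^{S+3}$. By Lemma 9 its cluster has positive gain, and so contains a full machine. Lemma 10 gives an $(x,k,2^{S+3})$-witness with $k\ge1$.

There are $m^2$ ports, and $Q^{2^{S+3}}\ge m^8$. By Lemma 11, one of these witnesses exists with probability at most
$$m^2\Big(\sum_{k\ge\ell}4e^{-k}+m^{-8}\sum_{k\ge1}4e^{-k}\Big)\le12m^{-6}.$$

Thus, with probability at least $1-14m^{-6}\ge1-1/m$, the execution on every admissible sequence is good. The bound (7) completes the proof. ∎

## 6. Proof of Theorem 1

**Rounding.** Round every finite size up to a multiple of $\mu/n$. The size vectors now have countable ranges. The new optimum $\mathrm{OPT}'$ satisfies $\mathrm{OPT}'\le\mathrm{OPT}+\mu$, so $\mathbb E[\mathrm{OPT}']\le2\mu$. It suffices to bound the makespan under the rounded sizes.

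**Scales.** For $d\ge0$ let $\tau_d=2^{d+2}\mu$. By Markov's inequality, $\Pr[\mathrm{OPT}'>\tau_d]\le1/2$. So (2) holds after all sizes are divided by $4\tau_d$. Let $\mathrm{RUN}_d$ be the resulting procedure. The marks of job $j$ at scale $d$ are generated from random bits reserved for the pair $(j,d)$, and are computed only when needed.

Call a sequence of distinct marked jobs *$d$-bad* if its optimum is at most $\tau_d$ and $\mathrm{RUN}_d$ aborts or exceeds makespan $4\Lambda\tau_d$ on it. This depends only on the jobs in the sequence and their marks at scale $d$. By Proposition 5, a $d$-bad sequence exists with probability at most $1/m$.

**The algorithm.** Start in phase 0. When a job arrives during phase $d$, compute the makespan $\alpha$ of $\mathcal A$ on all jobs seen so far, including the new one.

- If $\alpha\le\tau_d$, pass the job to $\mathrm{RUN}_d$.
- Otherwise, assign the job to a machine on which its size is smallest. Then start phase $d'$, where $d'$ is least with $\alpha\le\tau_{d'}$. The procedure $\mathrm{RUN}_{d'}$ starts from its empty state.

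If $\mathrm{RUN}_d$ aborts or is about to exceed makespan $4\Lambda\tau_d$, phase $d$ *fails*. In that case the current job, and every later job passed to $\mathrm{RUN}_d$, goes instead to a machine on which its size is smallest.

**The cost of one phase.** The jobs passed to $\mathrm{RUN}_d$ have optimum at most $\tau_d$. In particular, their minimum sizes sum to at most $m\tau_d$. The job that starts the phase has minimum size at most $\tau_d$. So phase $d$ adds at most $(4\Lambda+1)\tau_d$ to the makespan, plus at most $m\tau_d$ if it fails.

**The probability of one phase.** Put $\beta_0=1$, and $\beta_d=\Pr[\mathrm{OPT}'>\tau_d/4]$ for $d\ge1$.

If phase $d\ge1$ starts, then $\alpha>\tau_d/2$ at that moment. The jobs seen by then therefore have optimum greater than $\tau_d/4$. So phase $d$ starts with probability at most $\beta_d$.

If the phase also fails, there is a $d$-bad sequence disjoint from those jobs. By Lemma 3, phase $d$ starts and fails with probability at most $\beta_d/m$. For $d=0$ the same bound is Proposition 5 itself.

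These bounds concern only the existence of certain sets of marked jobs. They therefore hold however the arrival order is chosen.

**Expected makespan.** Summing a geometric series gives
$$\sum_{d\ge0}\tau_d\beta_d=4\mu+\mathbb E\Big[\sum_{d\ge1:\ \tau_d<4\mathrm{OPT}'}\tau_d\Big]\le4\mu+8\,\mathbb E[\mathrm{OPT}']\le20\mu .$$
Therefore
$$\mathbb E[\mathrm{ALG}]\le\sum_{d\ge0}\Big((4\Lambda+1)\tau_d\beta_d+m\tau_d\cdot\frac{\beta_d}m\Big)\le20(4\Lambda+2)\,\mu=O(\log\log m)\cdot\mu .$$

**The high-probability bound.** Since $\tau_d\ge4\mu$, we have $\sum_d\beta_d\le5$. So with probability at least $1-5/m$, no phase fails. The last phase has $\tau_d\le4(\mathrm{OPT}+\mu)$. When no phase fails, it follows that
$$\mathrm{ALG}\le8(4\Lambda+1)(\mathrm{OPT}+\mu).$$

**Resources.** Each job needs one call to $\mathcal A$ on the jobs seen so far, and at most one feasibility linear program in Step (d). It also needs at most $D_S+1=\mathrm{poly}(m)$ samples from $q_j$. Each of these takes at most two simulated instances and two calls to $\mathcal A$ in expectation. This completes the proof of Theorem 1. ∎

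## References

[1] J. Aspnes, Y. Azar, A. Fiat, S. Plotkin, O. Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. *J. ACM*, 1997.

[2] Y. Azar, A. Broder, A. Karlin, E. Upfal. Balanced allocations. *SIAM J. Comput.*, 1999.

[3] Y. Azar, J. Naor, R. Rom. The competitiveness of on-line assignments. *J. Algorithms*, 1995.

[4] N. Bansal, M. Prabhu, S. Singla, S. M. Sundaram. Online graph balancing and the power of two choices. arXiv:2604.04159, 2026.

[5] J. van den Berg, H. Kesten. Inequalities with applications to percolation and reliability. *J. Appl. Probab.*, 1985.

[6] I. J. Good. The population frequencies of species and the estimation of population parameters. *Biometrika*, 1953.

[7] S. Im, R. Kumar, S. Li, A. Petety, M. Purohit. Online load and graph balancing for random order inputs. *SPAA*, 2024. arXiv:2405.07949.

[8] K. Kenthapadi, R. Panigrahy. Balanced allocation on graphs. *SODA*, 2006.

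[9] T. Kesselheim, M. Molinaro, K. Patton, S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.

[10] R. Kumar, R. Levin, J. Naor, D. Panigrahi. Stochastic caching via subset entropy. *APPROX*, 2026. arXiv:2607.03947.

[11] S. Lattanzi, T. Lavastida, B. Moseley, S. Vassilvitskii. Online scheduling via learned weights. *SODA*, 2020.

[12] S. Li, J. Xian. Online unrelated machine load balancing with predictions revisited. *ICML*, 2021.

[13] V. Manshadi, S. Oveis Gharan, A. Saberi. Online stochastic matching: online actions based on offline statistics. *Math. Oper. Res.*, 2012.

[14] J. K. Lenstra, D. Shmoys, É. Tardos. Approximation algorithms for scheduling unrelated parallel machines. *Math. Programming*, 1990.

[15] D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.*, 2000.
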